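\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\bbox}{\ \hfill\rule[-1mm]{2mm}{3.2mm}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Cyclicity of nilpotent centers and foci]
{The local Hilbert problem for nilpotent centers and foci: a quartic lower bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 34C07. Secondary 34C23, 34C37.}
\keywords{nilpotent center, cyclicity, Andreev number, Li\'enard system, polycycle}

\begin{abstract}
We study how many limit cycles can be born at a nilpotent singular point of a planar vector field. We prove that every nilpotent center or focus with Andreev number $k$ has cyclicity at least $k^2/1536-O(k)$. If the vector field is polynomial of degree $n$, perturbations of degree $3n$ suffice. Moreover, we exhibit Hamiltonian nilpotent centers of degree $n$ from which more than $10^{-5}n^4$ limit cycles bifurcate inside the class of degree $n$, for $n$ large. Hence the number of small limit cycles at a singular point with non--zero linear part is not bounded by any multiple of the number of coefficients.
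\end{abstract}

\maketitle

\section{Introduction and statement of the main results}\label{s1}

Hilbert's 16th problem asks for the maximum number $H(n)$ of limit cycles of a polynomial differential system of degree $n$ in $\R^2$. Its local version, the {\it cyclicity problem}, asks how many limit cycles can be born at a single singular point. We are concerned with the growth of this second number with $n$ when the singular point is nilpotent.

Let $X_\mu$ be a family of analytic vector fields and let $p$ be a singular point of $X_0$. The {\it cyclicity} of $p$ in the family is the supremum of the integers $N$ with the following property: for every neighborhood $U$ of $p$ there are arbitrarily small values of $\mu$ for which $X_\mu$ has at least $N$ limit cycles in $U$. If $X_0$ is polynomial of degree at most $n$, we write $c_n(p)$ for the cyclicity of $p$ in the family of all polynomial vector fields of degree at most $n$.

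A center or a focus is called a {\it monodromy} singular point. No limit cycle bifurcates from such a point unless the trace of its linear part vanishes. In that case an affine change of variables and a rescaling of the time give one of the forms
\begin{align}
\dot x&=-y+F_1(x,y), & \dot y&=x+F_2(x,y); \label{lin}\\
\dot x&=y+F_1(x,y), & \dot y&=F_2(x,y); \label{nil}\\
\dot x&=F_1(x,y), & \dot y&=F_2(x,y); \label{deg}
\end{align}
with $F_1$ and $F_2$ of order at least two at the origin. The point is then said to be {\it of linear type}, {\it nilpotent} or {\it degenerate}, respectively.

The degenerate case contains the global problem. Indeed, let $X$ be a polynomial vector field with $N$ hyperbolic limit cycles, and let $Z$ be a homogeneous center of degree $n>\deg X$. These cycles persist in $X+\delta Z$ for $\delta>0$ small. Hence $Z+\delta^{-1}\rho^nX(\cdot/\rho)$ has $N$ limit cycles which shrink to the origin, and this vector field tends to $Z$ as $\rho\searrow0$. So the truly local cases are \eqref{lin} and \eqref{nil}. We denote by $\mathcal M(n)$ and $\mathcal N(n)$ the suprema of $c_n(p)$ over the monodromy singular points of linear type and over the nilpotent ones, respectively.

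Systems of degree $n$ have $(n+1)(n+2)$ coefficients, and the classical methods spend one of them on each small limit cycle. This count lies behind the conjecture $\mathcal M(n)=n^2+3n-6$, see \cite{G,GGT}, and the published lower bounds for $\mathcal M(n)$ have order $n^2$, see for instance \cite{Mov}. Nilpotent points have been studied mostly with generalized Liapunov constants, see \cite{AG,GS,HR1}. In \cite{GGL} the cyclicity of a nilpotent center is bounded by that of nearby linear type centers, under two convergence hypotheses, but its growth with the degree is not considered.

For the global problem the count of coefficients has recently been shown to be misleading. Liu, Qin and Sun \cite{LQS} proved that $H(n)\ge cn^{2.22}$, and Lundberg \cite{Lu} that $H(n)\ge\lfloor n/12\rfloor^4$ for $n\ge24$. The finiteness of $H(n)$ has been announced in \cite{O}. The limit cycles of \cite{LQS,Lu} come from a polycycle and from a period annulus. As far as we know, it was open whether more than $O(n^2)$ limit cycles can be born at a singular point whose linear part is not zero. We shall show that they can.

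Write $P=y+F_1$ and $Q=F_2$ for the components of system \eqref{nil}. Let $y=\eta(x)$ be the solution of $P=0$ through the origin, and set
\[
\alpha(x)=Q(x,\eta(x)),\qquad \beta(x)=(P_x+Q_y)(x,\eta(x)).
\]
The nilpotent monodromy singular points were determined by Andreev \cite{An}.

\medskip

\noindent{\bf Andreev's Theorem.} {\it The origin of the analytic system \eqref{nil} is a center or a focus if and only if there is an integer $k\ge2$ such that
\begin{equation}\label{and}
\alpha(x)=-ax^{2k-1}+O(x^{2k}),\qquad \beta(x)=bx^{k-1}+O(x^k),
\end{equation}
with $a>0$ and $b^2<4ka$.}

\medskip

The integer $k$ is the {\it Andreev number} of the singular point. We can now state the main result.

\begin{theorem}[{\bf Nilpotent Cyclicity Theorem}]\label{t1}
Assume that the origin of the analytic system \eqref{nil} is a center or a focus with Andreev number $k\ge112$. Then the following statements hold.
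\begin{itemize}
\item[(a)] There are analytic functions $S_1,\dots,S_{2k-1}$ such that the cyclicity of the origin in the family
\begin{equation}\label{fam}
\dot x=P(x,y),\qquad \dot y=Q(x,y)-\sum_{i=1}^{2k-1}\mu_iS_i(x,y)
\end{equation}
is at least
\begin{equation}\label{bound}
6\left\lfloor\frac{k-16}{96}\right\rfloor^2-1.
\end{equation}
\item[(b)] If $P$ and $Q$ are polynomials of degree at most $n$, then the $S_i$ can be chosen to be polynomials of degree at most $3n$.
\end{itemize}
\end{theorem}

Thus the number of limit cycles is quadratic in the number of parameters. No Liapunov constant is required to vanish.

The Andreev number can itself be quadratic in the degree. This leads to the next result, which involves the {\it Li\'enard systems}
\begin{equation}\label{lie}
\dot x=y,\qquad \dot y=-g(x)-f(x)y,
\end{equation}
where $f$ and $g$ are real polynomials.

\begin{theorem}\label{t2}
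For $m\ge8$ the Hamiltonian system of degree $n=4m-1$
\begin{equation}\label{ex}
\dot x=y-x^m+y^{4m-1},\qquad \dot y=mx^{m-1}(y-x^m)
\end{equation}
has a nilpotent center $p$ at the origin, and the following statements hold.
\begin{itemize}
\item[(a)] $c_n(p)\ge 6\lfloor (m^2-8)/48\rfloor^2-1$. Consequently
\[
\liminf_{n\to\infty}\frac{\mathcal N(n)}{n^4}\ge\frac1{98304}>10^{-5}.
\]
\item[(b)] If some system \eqref{lie} with $\deg f\le2m^2-2$ and $\deg g\le2m^2-1$ has $N$ hyperbolic limit cycles, then $c_n(p)\ge N$.
\end{itemize}
\end{theorem}

So the order of growth found in \cite{Lu} for $H(n)$ is already reached in an arbitrarily small neighborhood of a nilpotent center. By statement (b), a polynomial upper bound for $\mathcal N(n)$ would give one for the hyperbolic limit cycles of Li\'enard systems, a question included in Smale's 13th problem \cite{Sm}. We do not claim that the exponent $4$ is optimal, and our results do not decide whether $\mathcal M(n)=O(n^2)$.

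The proofs of Theorems \ref{t1} and \ref{t2} are given in Section \ref{s2}. They resemble the argument with which Giacomini, Gin\'e and Llibre \cite{GGL} showed that nilpotent centers are limits of linear type centers, see also \cite{GGGL}. These authors pass to a normal form, add there a term $-\e x$ which makes the singular point elementary, and carry the perturbation back to the original variables, where only a finite jet of it is needed. We also change variables, but instead of one term we add a whole Li\'enard system written at a very small scale. The nilpotent point then splits into many elementary ones.

That rescalings of nilpotent unfoldings lead to Li\'enard systems is well known, see \cite{DRSZ,Ro}. In Theorem \ref{t2} the degree is kept low by replacing $x^{mq+r}$ with $x^ry^q$, as in \cite{Lu}. Theorem \ref{t1}(b) extends this saving to every nilpotent point.

The Li\'enard systems that we insert are provided by the following result. We say that a function {\it alternates at $N$ points} if it takes non--zero values of alternating signs at points $z_1<\dots<z_N$.

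\begin{theorem}\label{t3}
For every integer $j\ge1$ there is a system \eqref{lie} with $\deg f\le48j+7$ and $\deg g\le96j+15$ having a Poincar\'e map $\Pi$, defined on a compact transversal segment, such that $\Pi(z)-z$ alternates at $6j^2$ points.
\end{theorem}

For Li\'enard systems of degree $d$, lower bounds of order $d\log d$ can be found in \cite{ACDP,HR2}. We prove Theorem \ref{t3} in Section \ref{s3} by breaking a polycycle contained in a hyperelliptic invariant curve. Such curves were studied by \.Zo\l\k{a}dek \cite{Zo}.

The return map of the broken polycycle is modeled by a {\it chain of length $\ell$}, that is, a composition
\[
W=W_\ell\circ\dots\circ W_1,\qquad W_i(z)=z^{\nu_i}+a_i,
\]
with $a_i\in\R$, $\nu_i>0$ and $\nu_1\cdots\nu_\ell=1$. The chain is {\it admissible} on a compact interval $I\subset(0,\infty)$ if $W_i\circ\dots\circ W_1>0$ on $I$ for $i=1,\dots,\ell$. Compositions of this kind are a familiar model for return maps, see for instance \cite{DR}. In \cite{LQS}, with the help of a computer, examples with about $\ell^{1.11}$ fixed points are built and realized near polycycles of general polynomial systems. In Section \ref{s4} we obtain quadratically many fixed points from an elementary identity.

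\begin{proposition}\label{p4}
For every integer $j\ge1$ there is a chain $W$ of length $24j+1$, admissible on a compact interval $I$, such that $W(z)-z$ alternates at $6j^2$ points of $I$.
\end{proposition}

Two standard facts on hyperbolic saddles are recalled in the Appendix.

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{s2}

Throughout this section system \eqref{nil} satisfies \eqref{and}. Since $P_y(0,0)=1$, the functions $x$ and $v=P(x,y)$ are analytic coordinates near the origin, and $v=0$ is the curve $y=\eta(x)$. We write $\langle h_1,\dots,h_r\rangle$ for the ideal of analytic germs generated by $h_1,\dots,h_r$.

We say that real analytic germs $u_0,\dots,u_{k-1},w$ are {\it adapted} if
\begin{equation}\label{ad}
P_y\,u_i-x^i\in\langle x^k,v\rangle\quad(0\le i<k),\qquad w-v\in\langle x^k,xv,v^2\rangle.
\end{equation}

\begin{proposition}\label{p5}
Let $u_0,\dots,u_{k-1},w$ be adapted, and let $g(x)=\sum_{i=0}^{k-1}g_ix^i$ and $f(x)=\sum_{i=0}^{k-2}f_ix^i$. For $\rho>0$ set $\sigma=\rho^{k-1/2}$ and
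\begin{equation}\label{S}
S_\rho=\sum_{i=0}^{k-1}\rho^{2k-2-i}g_iu_i+\sum_{i=0}^{k-2}\rho^{k-3/2-i}f_i\,wu_i.
\end{equation}
Then, in the variables $X=x/\rho$, $Y=v/\sigma$ and the time $\sigma t/\rho$, the system
\begin{equation}\label{pert}
\dot x=P,\qquad \dot y=Q-S_\rho
\end{equation}
becomes
\begin{equation}\label{resc}
X'=Y,\qquad Y'=-g(X)-f(X)Y+O(\rho^{1/2}).
\end{equation}
The remainder is analytic in $(X,Y)$, and the estimate is uniform on compact subsets of $\C^2$ as $\rho\searrow0$.
\end{proposition}

\noindent{\it Proof}: In the coordinates $(x,v)$ system \eqref{pert} reads
\[
\dot x=v,\qquad \dot v=U-P_yS_\rho,\qquad\text{where } U=P_xP+P_yQ.
\]
For fixed $x$ we have $\partial_v=P_y^{-1}\partial_y$, so
\[
U_v=P_x+Q_y+\frac{P_{xy}P+P_{yy}Q}{P_y}.
\]
On $v=0$ we have $P=0$ and $Q=\alpha(x)$. By \eqref{and} we get $U(x,0)=O(x^{2k-1})$ and $U_v(x,0)=O(x^{k-1})$, that is, $U\in\langle x^{2k-1},x^{k-1}v,v^2\rangle$.

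After the rescaling, $X'=Y$ and $Y'=\rho\sigma^{-2}(U-P_yS_\rho)$. On a compact set of the variables $(X,Y)$,
\[
\rho\sigma^{-2}U=O(\rho^{2k}\sigma^{-2})+O(\rho^k\sigma^{-1})+O(\rho)=O(\rho^{1/2}).
\]
From \eqref{ad} we obtain, for $0\le i<k$,
\begin{align*}
\rho^{-i}P_yu_i&=X^i+O(\rho^{k-i})+O(\sigma\rho^{-i})=X^i+O(\rho^{1/2}),\\
\sigma^{-1}w&=Y+O(\rho^k\sigma^{-1})+O(\rho)+O(\sigma)=Y+O(\rho^{1/2}).
\end{align*}
Finally, \eqref{S} gives
\[
\rho\sigma^{-2}P_yS_\rho=\sum_{i=0}^{k-1}g_i\,\rho^{-i}P_yu_i+\sigma^{-1}w\sum_{i=0}^{k-2}f_i\,\rho^{-i}P_yu_i ,
\]
and \eqref{resc} follows. \bbox

\medskip

All the powers of $\rho$ in \eqref{S} are positive. So \eqref{pert} belongs to the family \eqref{fam} defined by the $2k-1$ functions
\begin{equation}\label{list}
u_0,\dots,u_{k-1},\ wu_0,\dots,wu_{k-2},
\end{equation}
and its parameters tend to zero with $\rho$. For $g(x)=x$ and $f=0$ we have $S_\rho=\e u_1$ with $\e=\rho^{2k-3}$, which is a perturbation of the kind used in \cite{GGL}.

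\medskip

\noindent{\it Proof of Theorem \ref{t1}(a)}: The germs $u_i=x^i/P_y$ and $w=P$ are adapted. We show that for any adapted germs the cyclicity in the family defined by \eqref{list} is at least \eqref{bound}.

Let $j=\lfloor(k-16)/96\rfloor\ge1$, and take $f$ and $g$ from Theorem \ref{t3}. Then $\deg g\le k-1$ and $\deg f\le k-2$, so Proposition \ref{p5} applies. By Cauchy's estimates, system \eqref{resc} converges to \eqref{lie} in the $C^1$ topology on compact sets. Hence for $\rho$ small it has a Poincar\'e map $\Pi_\rho$ on the segment of Theorem \ref{t3}, and $\Pi_\rho(z)-z$ alternates at the same $6j^2$ points.

This function is analytic and not identically zero, so it has at least $6j^2-1$ zeros, all of them isolated. A periodic orbit meets a transversal segment at most once. Therefore these zeros give $6j^2-1$ different limit cycles. They lie in a compact set of the plane $(X,Y)$ which does not depend on $\rho$, so in the original variables they tend to the origin as $\rho\searrow0$. \bbox

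\medskip

\noindent{\it Proof of Theorem \ref{t1}(b)}: Take $w=P$. It is enough to find real polynomials $u_i$ of degree at most $2n$ satisfying \eqref{ad}.

The origin $o$ is a smooth point of the curve $P=0$. Let $\mathcal C$ be the unique irreducible component of its complex projective closure through $o$, and let $e\le n$ be the degree of $\mathcal C$. The function $x$ is a local parameter of $\mathcal C$ at $o$, and by \eqref{and} the restriction of $Q$ to $\mathcal C$ has a zero of order $2k-1$ there. B\'ezout's Theorem gives $2k-1\le en$.

Consider the line bundle $\mathcal L=\mathcal O_{\mathcal C}(2n)(-k\,o)$. Its degree is
\[
2ne-k\ge\frac{3ne-1}{2}>e(e-3).
\]
The dualizing sheaf of $\mathcal C$ is $\mathcal O_{\mathcal C}(e-3)$, and it has degree $e(e-3)$. On an integral projective curve a line bundle of negative degree has no non--zero sections. So Serre duality \cite[III.7]{Ha} yields $H^1(\mathcal C,\mathcal L)=0$. Consequently the restriction map
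\[
H^0(\mathcal C,\mathcal O_{\mathcal C}(2n))\longrightarrow\C[x]/(x^k)
\]
is onto. Since $H^1(\mathbb P^2,\mathcal O(2n-e))=0$, every section of $\mathcal O_{\mathcal C}(2n)$ comes from a polynomial of degree at most $2n$. Thus there is such a polynomial $u_i$ with
\[
u_i(x,\eta(x))=\frac{x^i}{P_y(x,\eta(x))}+O(x^k).
\]
As $\eta$ and $P$ are real, we may replace the coefficients of $u_i$ by their real parts. Now \eqref{ad} holds, and the functions \eqref{list} have degree at most $3n$. \bbox

\medskip

\noindent{\it Proof of Theorem \ref{t2}}: System \eqref{ex} is $\dot x=E_y$, $\dot y=-E_x$ with
\[
E=\frac{(y-x^m)^2}{2}+\frac{y^{4m}}{4m}.
\]
The origin is a strict minimum of $E$ and its only critical point, so it is a center. We have $\beta=0$ and $\eta=x^m-\eta^{4m-1}$. Hence
\[
\alpha(x)=-mx^{m-1}\eta(x)^{4m-1}=-mx^{4m^2-1}+\cdots,
\]
and the Andreev number is $k=2m^2$.

For $0\le i<k$ write $i=mq+r$ with $0\le r<m$ and $0\le q<2m$, and set
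\[
u_i=x^ry^q,\qquad w=y-x^m.
\]
On $v=0$ both $y/x^m$ and $P_y$ are equal to $1+O(x^{4m^2-2m})$, and $4m^2-2m\ge k$. This gives the first condition in \eqref{ad}. Moreover $y\in\langle x^m,v\rangle$, so $w-v=-y^{4m-1}\in\langle x^k,xv,v^2\rangle$. Therefore these polynomials are adapted.

The functions \eqref{list} have degree at most $(m-1)+(2m-1)+m<n$. So the proof of Theorem \ref{t1}(a) shows that $c_n(p)$ is at least \eqref{bound} with $k=2m^2$. This is the bound of statement (a), and it is asymptotic to $m^4/384$. For arbitrary $n$ we take $m=\lfloor(n+1)/4\rfloor$, and we obtain the lower limit $1/(384\cdot4^4)=1/98304$.

Statement (b) follows from Proposition \ref{p5}, because hyperbolic limit cycles persist under $C^1$--small perturbations. \bbox

\begin{remark}
{\rm The proof of Theorem \ref{t1} only uses that $\alpha$ has finite order at least $2k-1$ and that $\beta=O(x^{k-1})$. So the theorem also holds for the nilpotent cusps and saddles with these properties.}
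\end{remark}

\section{Proof of Theorem \ref{t3}}\label{s3}

Let $W$ be the chain of Proposition \ref{p4}. It has length $\ell=24j+1$, exponents $\nu_i$ and translations $a_i$, and it is admissible on $I$. Put
\[
L=\ell+2=24j+3,\qquad \nu_{\ell+1}=2,\qquad \nu_{\ell+2}=\tfrac12 ,
\]
so that $\nu_1\cdots\nu_L=1$. We shall build a system \eqref{lie} with $\deg f\le2L+1$ and $\deg g\le4L+3$ whose Poincar\'e map, suitably rescaled, is as close to $W$ as we wish. These are the degrees stated in Theorem \ref{t3}.

\medskip

\noindent{\it Step 1. A polycycle with prescribed hyperbolicity ratios.} Let
\[
b_i=\frac{1-\nu_i}{1+\nu_i}\in(-1,1),\qquad i=1,\dots,L,
\]
and fix $\kappa<1$ with $\kappa>|b_i|$ for all $i$. Set $q(x)=1-x^2$, and let $h$ be the polynomial of degree $L$ defined by
\[
h(\cos\theta)\sin\theta=\kappa\sin(L+1)\theta .
\]
The function $h\sqrt q$ takes the values $\pm\kappa$ alternately at $L+1$ points of $(-1,1)$. So there are $-1<x_1<\dots<x_L<1$ with $h(x_i)\sqrt{q(x_i)}=(-1)^{L-i}b_i$. Define
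\[
p=\prod_{i=1}^L(x-x_i),\qquad r=xp-qp',
\]
\[
f_0=hr-(phq)',\qquad g_0=pr(1-h^2q).
\]
Then $\deg f_0\le2L+1$ and $\deg g_0\le4L+3$. Let $X_0$ be the vector field of \eqref{lie} with $f=f_0$ and $g=g_0$.

At $x_i$ we have $f_0=-2hqp'$ and $g_0'=-q\,p'^2(1-h^2q)$, and the sign of $p'$ is $(-1)^{L-i}$. Hence $s_i=(x_i,0)$ is a singular point with eigenvalues
\[
hqp'\pm\sqrt q\,|p'|=\sqrt q\,|p'|\,(b_i\pm1).
\]
It is a saddle with hyperbolicity ratio $(1-b_i)/(1+b_i)=\nu_i$.

Write $x=\cos\theta$ and $u=\sin\theta$, and consider the closed curve
\[
\gamma(\theta)=\bigl(x,\ pu(1+hu)\bigr)=\bigl(x,\ p(u+hq)\bigr).
\]
Note that $1+hu\ge1-\kappa>0$. The derivative
\[
\gamma'(\theta)=\bigl(-u,\ r-u(phq)'\bigr)
\]
never vanishes, because $r=xp\ne0$ when $u=0$. Using $u^2=q$ we find that on $\gamma$
\[
g_0+f_0y=p\bigl(r-hq(phq)'+uf_0\bigr)=p(1+hu)\bigl(r-u(phq)'\bigr).
\]
Therefore
\[
X_0(\gamma(\theta))=-p\,(1+hu)\,\gamma'(\theta).
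\]
So the $2L$ zeros of $p(\cos\theta)$ divide $\gamma$ into $2L$ arcs, and each arc is an orbit which connects saddles.

Over each interval $(x_i,x_{i+1})$ there is one arc in $y>0$ and one in $y<0$. The other two arcs are loops, one through $(1,0)$ and one through $(-1,0)$. Since $\dot x=y$, the arcs form a polycycle which is described in the following order:
\begin{itemize}
\item the upper arcs $\Gamma_1,\dots,\Gamma_{L-1}$, from $s_1$ to $s_L$;
\item the right loop $\Gamma_L$;
\item the lower arcs $\Gamma_{L+1},\dots,\Gamma_{2L-1}$, from $s_L$ to $s_1$;
\item the left loop $\Gamma_{2L}=\Gamma_0$.
\end{itemize}
The corner between $\Gamma_{i-1}$ and $\Gamma_i$ is the upper hyperbolic sector of $s_i$ if $i\le L$, and the lower hyperbolic sector of $s_{2L+1-i}$ if $i>L$. All these sectors lie to the left of the direction of motion. We put $\nu_i=\nu_{2L+1-i}$ for $L<i\le2L$, so that the $i$--th corner has ratio $\nu_i$.

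\medskip

\noindent{\it Step 2. The connections can be broken independently.} Let $\mathcal T$ be the space of real trigonometric polynomials of degree at most $L$. For $\mu\in\mathcal T$ write
\[
\mu(\theta)\sin\theta=\mu_0(x)+u\,\mu_1(x),\qquad \deg\mu_0\le L+1,\quad \deg\mu_1\le L .
\]
Let $X_\mu$ be the vector field of \eqref{lie} with
\[
f=f_0+p\mu_1,\qquad g=g_0+p^2(\mu_0-hq\mu_1).
\]
We still have $\deg f\le2L+1$ and $\deg g\le4L+3$. The points $s_i$ remain singular and keep their linear parts. On $\gamma$ we have $(g-g_0)+(f-f_0)y=p^2u\mu$, and so
\begin{equation}\label{wedge}
X_0\wedge(X_\mu-X_0)=-p^3u^2(1+hu)\,\mu(\theta).
\end{equation}

Choose a short transversal segment $\Sigma_i$ through a point of $\Gamma_i$, oriented towards the left of the motion, with $\Sigma_0=\Sigma_{2L}$. For $\mu$ small, let $z$ be the signed distance on $\Sigma_i$ measured from the stable separatrix which continues $\Gamma_i$. Let $d_i(\mu)$ be the coordinate $z$ of the unstable separatrix which continues $\Gamma_i$.

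We claim that $d=(d_1,\dots,d_{2L}):\mathcal T\to\R^{2L}$ is a submersion at $\mu=0$. By \eqref{wedge} and statement (A) of the Appendix, $Dd_i(0)\mu$ is the integral of $\mu$ along $\Gamma_i$ against a weight. This weight has a constant sign $\epsilon_i$, except for at most one zero.

Suppose that $\sum\lambda_iDd_i(0)=0$ with some $\lambda_i\ne0$. Assign to the arc $\Gamma_i$ the sign of $\lambda_i\epsilon_i$, or the sign $+$ if $\lambda_i=0$. Along the circle of the variable $\theta$ these signs change at an even number $2s\le2L$ of points $\theta_1,\dots,\theta_{2s}$. So one of the two functions
\[
\mu=\pm\prod_{l=1}^{2s}\sin\frac{\theta-\theta_l}{2}\in\mathcal T
\]
has the assigned sign on every arc. For this $\mu$ we get $\sum\lambda_iDd_i(0)\mu>0$, a contradiction. This proves the claim.

In particular, every small vector of $\R^{2L}$ is of the form $d(\mu)$, with $\mu$ tending to zero together with the vector.

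\medskip

\noindent{\it Step 3. The Poincar\'e map.} By statement (B) of the Appendix, the transition from $\Sigma_{i-1}$ to $\Sigma_i$ is defined for small $z>0$ and has the form
\[
\Pi_i(z)=d_i(\mu)+z^{\nu_i}\bigl(c_i+o(1)\bigr)\qquad\text{as }(z,\mu)\to(0,0),
\]
with $c_i>0$. For $\delta>0$ define $\delta_0=\delta$ and $\delta_i=c_i\delta_{i-1}^{\nu_i}$. All the $\delta_i$ tend to zero with $\delta$. Since $\nu_1\cdots\nu_{2L}=1$, we have $\delta_{2L}=C\delta$, where $C>0$ depends only on the $c_i$ and the $\nu_i$.

Given $A>0$, consider the chain $W^A$ with exponents $\nu_1,\dots,\nu_L$ and translations
\[
(\tilde a_1,\dots,\tilde a_L)=\bigl(a_1,\dots,a_{\ell-1},\ a_\ell+A,\ (C^2-1)A^2,\ -CA\bigr).
\]
Then
\[
W^A=\sqrt{C^2A^2+2AW+W^2}-CA .
\]
This chain is admissible on $I$, and $CW^A\to W$ uniformly on $I$ as $A\to\infty$. Fix $A$ so large that $CW^A(z)-z$ alternates at $6j^2$ points of $I$. Put $\tilde a_i=0$ for $L<i\le2L$.

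By Step 2, for $\delta$ small there is $\mu(\delta)$, tending to zero with $\delta$, such that $d_i(\mu(\delta))=\delta_i\tilde a_i$ for all $i$. For this value of the parameter,
\[
\delta_i^{-1}\Pi_i(\delta_{i-1}z)\longrightarrow z^{\nu_i}+\tilde a_i\qquad\text{as }\delta\searrow0,
\]
uniformly on compact subsets of $(0,\infty)$. The first $L$ limit maps compose to $W^A$. The last $L$ compose to $z\mapsto z^{\nu_1\cdots\nu_L}=z$.

As $W^A$ is admissible, the Poincar\'e map $\Pi=\Pi_{2L}\circ\dots\circ\Pi_1$ is defined on $\delta I$ for $\delta$ small, and
\[
\delta^{-1}\Pi(\delta z)\longrightarrow CW^A(z)
\]
uniformly on $I$. Hence $\Pi(z)-z$ alternates at $6j^2$ points of $\delta I$ when $\delta$ is small enough. \bbox

\section{On the fixed points of the chains}\label{s4}

In this section we prove Proposition \ref{p4}. The oscillations come from the real part of a high power of a complex algebraic function, repeated at widely separated scales. We learned this mechanism from \cite{Lu}, where the function is a moving pole of a Melnikov integrand. Here it is a complex branch of a cube root, and a trace identity expresses it through the real branch.

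\medskip

\noindent{\it Proof of Proposition \ref{p4}}: Put $M=2j$, $N=3j$ and $K=6M$. Let $\omega=e^{2\pi i/3}$. For $z>0$ write $\xi=(1+z)^{1/3}>1$ and define
\[
\varphi(z)=\frac{\xi^2}{(\xi-1)^K},\qquad R(z)=2\operatorname{Re}\frac{(\omega\xi)^2}{(\omega\xi-1)^K}.
\]
The sum
\[
\varphi+R=\sum_{l=0}^2\frac{(\omega^l\xi)^2}{(\omega^l\xi-1)^K}
\]
is a rational function of $\xi$ which is invariant under $\xi\mapsto\omega\xi$. So it is a rational function of $z=\xi^3-1$. Its only pole is $z=0$, of order at most $K$, and it vanishes at infinity. Hence there are real numbers $e_1,\dots,e_K$ such that
\begin{equation}\label{trace}
R(z)=\sum_{l=1}^Ke_lz^{-l}-\varphi(z).
\end{equation}

Let $\vartheta$ be the argument of $\omega\xi-1$. It decreases from $5\pi/6$ to $2\pi/3$ as $z$ runs over $(0,\infty)$, and
\[
R(z)=2\xi^2|\omega\xi-1|^{-K}\cos\Bigl(\frac{4\pi}3-K\vartheta\Bigr).
\]
The argument of the cosine increases from $4\pi/3-5M\pi$ to $4\pi/3-4M\pi$, so it passes through $M$ consecutive multiples of $\pi$. Therefore $R$ alternates at $M$ points $z_1<\dots<z_M$. Moreover $|\omega\xi-1|\ge\xi$ and $K\ge12$, so $|R(z)|\le2(1+z)^{-2}$. Thus $\widetilde R(z)=zR(z)$ tends to zero both as $z\searrow0$ and as $z\to\infty$.

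For $\Lambda>z_M/z_1$ define
\[
V(z)=\frac1z\sum_{l=1}^N\widetilde R(\Lambda^{-l}z)=\sum_{l=1}^N\Lambda^{-l}R(\Lambda^{-l}z).
\]
At the point $z=\Lambda^lz_i$, the value $zV(z)$ tends to $\widetilde R(z_i)$ as $\Lambda\to\infty$. Since $M$ is even, $R(z_M)$ and $R(z_1)$ have opposite signs. So we can fix $\Lambda$ such that $V$ alternates at the $NM=6j^2$ points $\Lambda^lz_i$. Let $I\subset(0,\infty)$ be a compact interval containing them.

By \eqref{trace}, the function $V$ is a linear combination of the $K$ powers $z^{-l}$ and of the $N$ functions $\varphi(\Lambda^{-l}z)$. The same $K$ powers serve for all the $N$ scales, and this is why $NM$ oscillations cost only $K+N$ terms.

Consider the increasing diffeomorphisms of $(0,\infty)$
\begin{align*}
\chi_l(z)&=z^{l+1}, && 1\le l\le K,\\
\chi_{K+l}(z)&=\bigl((z+\Lambda^l)^{1/3}-\Lambda^{l/3}\bigr)^{K+1}, && 1\le l\le N.
\end{align*}
The function $1/\chi_l'$ is a positive multiple of $z^{-l}$ for $l\le K$, and $1/\chi_{K+l}'$ is a positive multiple of $\varphi(\Lambda^{-l}z)$. So $V=\sum_{l=1}^{K+N}\lambda_l/\chi_l'$ for some real numbers $\lambda_l$. Set
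\[
T_l(z)=\chi_l^{-1}\bigl(\chi_l(z)+\e\lambda_l\bigr),\qquad W=T_{K+N}\circ\dots\circ T_1 .
\]
Then $W(z)=z+\e V(z)+O(\e^2)$ uniformly on $I$. Hence $W(z)-z$ alternates at $6j^2$ points for $\e>0$ small.

It remains to write $W$ as a chain. The map $T_K\circ\dots\circ T_1$ is obtained by applying successively the $K+1$ maps
\[
z^2+\e\lambda_1,\quad z^{3/2}+\e\lambda_2,\quad\dots,\quad z^{(K+1)/K}+\e\lambda_K,\quad z^{1/(K+1)} .
\]
The map $T_{K+l}$ is the translation by $\Lambda^l$, which we absorb into the preceding map, followed by the four maps
\[
z^{1/3}-\Lambda^{l/3},\quad z^{K+1}+\e\lambda_{K+l},\quad z^{1/(K+1)}+\Lambda^{l/3},\quad z^3-\Lambda^l .
\]
In each group the product of the exponents is $1$. So $W$ is a chain of length $K+1+4N=24j+1$. For $\e=0$ all its partial compositions are positive on $I$, and by compactness this remains true for $\e$ small. \bbox

\section{Appendix: Connections and corners of hyperbolic saddles}

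Let $X_\mu$ be an analytic family of planar vector fields, with $\mu$ near the origin of a finite dimensional vector space. The {\it hyperbolicity ratio} of a saddle with eigenvalues $\lambda^-<0<\lambda^+$ is $\nu=-\lambda^-/\lambda^+$. We write $X\wedge Y=X_1Y_2-X_2Y_1$. The two facts used in Section \ref{s3} are the following.

\medskip

\noindent(A) Let $\Gamma(t)$ be an orbit of $X_0$ going from a hyperbolic saddle to a hyperbolic saddle, possibly the same one, and let $\Sigma$ be a transversal segment through $\Gamma(0)$. For $\mu$ small, the stable and unstable separatrices which continue $\Gamma$ cut $\Sigma$ at points depending smoothly on $\mu$. The signed distance $d(\mu)$ between these points satisfies
\[
Dd(0)\mu=c\int_{-\infty}^{\infty}e^{-\int_0^t\dv X_0(\Gamma(s))\,ds}\,(X_0\wedge Y_\mu)(\Gamma(t))\,dt .
\]
Here $Y_\mu$ is the derivative of the family at $0$ in the direction $\mu$, and $c\ne0$ does not depend on $\mu$. See for instance \cite{Pe}.

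\medskip

\noindent(B) Assume that $X_\mu$ has a hyperbolic saddle whose ratio $\nu$ does not depend on $\mu$. Take transversal segments to a stable and to an unstable separatrix. Parametrize each of them by the distance to the corresponding separatrix of $X_\mu$, taken positive on the side of the hyperbolic sector that the two separatrices bound. Then the transition map between the segments is defined for $z>0$ and $\mu$ small, and it has the form
\[
z\longmapsto z^\nu\bigl(c(\mu)+\psi(z,\mu)\bigr).
\]
Here $c$ is continuous and positive, and $\psi(z,\mu)\to0$ as $z\searrow0$ uniformly in $\mu$. See \cite[Chapter 5]{Ro} and \cite{MV}.

\end{document}
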